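\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}

\newenvironment{pf}{\par\medskip\noindent{\em Proof. }}{\hfill $\square$\par\medskip}
\newenvironment{pfof}[1]{\par\medskip\noindent{\em Proof of #1. }}{\hfill $\square$\par\medskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}

\title{Conjugacy separability of 3-manifold groups\\ and their mapping tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $N$ be a finitely generated group that is virtually the fundamental group of a 3-manifold. We prove that the mapping torus of any automorphism of $N$ is hereditarily conjugacy separable. Hence all twisted conjugacy classes in $N$ are closed in the profinite topology. In particular, the fundamental group of every compact 3-manifold, orientable or not, is conjugacy separable, and so is that of every compact 4-manifold that fibres over the circle.
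\end{abstract}

A group is \emph{conjugacy separable} when any two non-conjugate elements remain non-conjugate in some finite quotient, and \emph{hereditarily} so when all its subgroups of finite index have this property. Wilton and Zalesskii \cite{WZ} proved that orientable graph manifolds have conjugacy separable fundamental group. With Hamilton \cite{HWZ}, and using work of Agol, Wise and Minasyan, they extended this to all compact orientable 3-manifolds. One cannot remove orientability simply by passing to a double cover, since conjugacy separability may be lost in a finite extension. Pr\'eaux \cite{Pr} solved the conjugacy problem for non-orientable 3-manifolds, but their conjugacy separability appears to have remained open.

We remove the hypothesis by proving a statement about all finite extensions and all automorphisms at once. By a \emph{virtual 3-manifold group} we mean a finitely generated group with a subgroup of finite index isomorphic to the fundamental group of a 3-manifold. The manifold may be reducible and may have any boundary.

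\begin{letterthm}\label{t:main}
Let $N$ be a virtual 3-manifold group and let $\phi$ be any automorphism of $N$. Then $N\rtimes_\phi\Z$ is hereditarily conjugacy separable, and the double cosets of its finitely generated abelian subgroups are closed in the profinite topology.
\end{letterthm}

The automorphism need not be induced by a homeomorphism. If $t$ is the stable letter and $x\in N$, then the conjugacy class of $xt$ is $\{gx\phi(g)^{-1}\mid g\in N\}\,t$. This gives our first corollary.

\begin{lettercor}\label{c:twisted}
Let $N$ be a virtual 3-manifold group, $\phi\in\mathrm{Aut}(N)$ and $x\in N$. The twisted conjugacy class $\{gx\phi(g)^{-1}\mid g\in N\}$ is closed in the profinite topology on $N$.
\end{lettercor}

The case $\phi=\mathrm{id}$ answers the question with which we began.

\begin{lettercor}\label{c:cs}
Every virtual 3-manifold group is conjugacy separable. This applies to the fundamental group of any compact 3-manifold, orientable or not, and of any compact 3-orbifold that is finitely covered by a manifold.
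\end{lettercor}

Theorem \ref{t:main} also applies to compact 4-manifolds that fibre over the circle. All these groups are finitely presented, so their conjugacy problems are solvable. The quotient $\Z$ cannot be replaced by an arbitrary finitely generated free group, because Miller \cite{Mil} found free-by-free groups with unsolvable conjugacy problem.

Apart from \cite{HWZ}, the closest earlier result is the theorem of Dahmani, Hughes, Kudlinska and Touikan \cite{DHKT} that free-by-cyclic groups are conjugacy separable. This is the case of a handlebody. Corollary \ref{c:cs} was known for virtual surface groups and Seifert-fibred manifolds \cite{Ma}, and for lattices in $\mathrm{Isom}(\mathbb{H}^3)$ \cite{CRZ}. In a related direction, Martino \cite{Ma2} has solved the conjugacy problem in mapping tori of torsion-free one-ended hyperbolic groups.

Reducible manifolds are a real difficulty here, since an automorphism can mix the factors of a free product. Our second theorem deals with this, and is not specific to 3-manifolds. Write $\cS$ for the class of finitely generated groups $N$ that satisfy the conclusion of Theorem \ref{t:main} for every $\phi$.

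\begin{letterthm}\label{t:free}
Let $A_1,\ldots,A_k$ be torsion-free one-ended groups in $\cS$, where $k\geq0$, and let $F$ be a finitely generated free group. Then $A_1*\cdots*A_k*F\in\cS$.
\end{letterthm}

As in \cite{WZ}, the proofs rest on a combination theorem, Theorem \ref{t:comb}, obtained from the action of a profinite completion on a profinite tree. The actions of mapping tori are not acylindrical, so an elliptic element may fix a very large subtree. We replace acylindricity by a condition on links, which we call sparseness. It forces the relevant part of the fixed subtree to be finite modulo the centralizer. For Theorem \ref{t:free} we also use Dehn filling and double cosets, following the strategy of \cite{DHKT}, in an induction modelled on that of Andrew, Guerch and Hughes \cite{AGH}. The idea of studying an element through the centralizer of a power comes from \cite{CZ,WZ}.

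\section{The profinite topology}

\subsection{Separability properties}

We write $\wh\Gamma$ for the profinite completion of a residually finite group $\Gamma$, and $\ol X$ for the closure of $X$ in $\wh\Gamma$. A subset $X\subseteq\Gamma$ is \emph{separable} if $\ol X\cap\Gamma=X$. A subgroup $H$ is \emph{fully separable} if all its subgroups of finite index are separable in $\Gamma$; equivalently, $H$ is separable and $\ol H=\wh H$. Retracts are fully separable. The set of conjugates of $a$ by elements of $U$ is written $a^U$.

\begin{defn}
A finitely generated group has property {\rm(C)} if it is hereditarily conjugacy separable. It has property {\rm(D)} if $HK$ is separable for all finitely generated abelian subgroups $H,K$. It is \emph{well separated} if it has both.
\end{defn}

If (D) holds and $H,K$ are finitely generated and virtually abelian, then every double coset $HgK$ is separable and $H$ is fully separable. Property (D) passes to subgroups and to overgroups of finite index. Property (C) passes to subgroups of finite index and to retracts. The next lemma is essentially due to Minasyan \cite{Mi1,Mi2}.

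\begin{lem}\label{l:approx}
Let $\Gamma$ be a finitely generated group.
\begin{enumerate}
\item Suppose $a$ lies in a finite-index subgroup of $\Gamma$ with property {\rm(C)}. If $\gamma\in\wh\Gamma$ and $b=\gamma a\gamma^{-1}\in\Gamma$, then $\gamma\in g\,\ol{C_\Gamma(a)}$ for some $g\in\Gamma$ with $gag^{-1}=b$.
\item Suppose $\Gamma$ has {\rm(D)}. If $H,K$ are finitely generated virtually abelian subgroups, then $\ol H\cap\Gamma\ol K=H\,\ol{H\cap K}$.
\end{enumerate}
\end{lem}
\begin{pf}
Let $U$ be an arbitrarily deep normal subgroup of finite index.

(1) The set $a^U=a^{U\langle a\rangle}$ is separable. Choose $u\in\Gamma\cap\gamma\ol U$. Then $u^{-1}bu\in\ol{a^U}\cap\Gamma=a^U$. So $\gamma\ol U$ meets $\{g\in\Gamma\mid gag^{-1}=b\}$, which is a coset of $C_\Gamma(a)$.

(2) Let $\eta\in\ol H\cap g\ol K$ with $g\in\Gamma$, and choose $u\in H$ with $\eta\in u\,\ol{H\cap U}$. Then $u^{-1}g$ lies in the closure of $(H\cap U)K$, hence in that set. So $\eta\ol U$ meets $H\cap gK$, which is a coset of $H\cap K$.
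\end{pf}

We start from the following known examples.

\begin{thm}\label{t:known}
Virtually polycyclic groups, virtual surface groups and lattices in $\mathrm{Isom}(\mathbb H^3)$ are well separated.
\end{thm}

For the first class see \cite{Re,Fo,LW}, and for the second \cite{Ma,Ni}. A lattice has a finite-index subgroup that is compact special and toral relatively hyperbolic \cite{Ag,Wi}. It therefore has (C), by Lemma 3.5 and Proposition 3.6 of \cite{CRZ}. It has (D) by \cite{HWZ}.

The first half of the next proof follows Martino's treatment of Seifert-fibred manifolds \cite{Ma}.

\begin{lem}\label{l:ext}
Let $Z=\langle z\rangle$ be an infinite cyclic normal subgroup of $\Gamma$. Suppose that $\Gamma/\langle z^n\rangle$ is residually finite for all $n\geq1$ and that $\Gamma/Z$ is well separated. Then $\Gamma$ is well separated.
\end{lem}
\begin{pf}
The hypotheses pass to subgroups of finite index, so for (C) it is enough to prove conjugacy separability. Let $a$ and $b=\gamma a\gamma^{-1}$ lie in $\Gamma$, with $\gamma\in\wh\Gamma$. We may assume $aZ=bZ$. By Lemma \ref{l:approx}, $\gamma\in\ol L$, where $L$ is the preimage of $C_{\Gamma/Z}(aZ)$. Now $L$ acts on $aZ\cong\Z$ by maps $i\mapsto\pm i+j$. So $a^L$ is finite or a finite union of cosets of some $\langle z^n\rangle$. It is therefore separable, and $b\in a^L$.

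For (D), let $g\in\Gamma\cap\ol{HK}$. As $HZK$ is separable we may assume $g\in Z$. Each $\Gamma/\langle z^n\rangle$ has a finite-index subgroup that embeds in $\Gamma/Z$, so it has (D). Hence $g\in HK\langle z^n\rangle$ for all $n$. Since $g\in Z$, we may replace $H$ here by $H_1=H\cap KZ$. So $g$ lies in the closure of $H_1K$ in the polycyclic group $KZ$, and $g\in H_1K$.
\end{pf}

\subsection{Mapping tori}

Let $G$ be finitely generated and residually finite. A \emph{mapping torus} of $G$ is a group $E$ with a non-zero homomorphism $h:E\to\Z$, the \emph{height}, whose kernel is $G$. Thus $G\in\cS$ means that all mapping tori of $G$ are well separated. In that case $G$ is well separated, being a retract of $G\times\Z$.

We have $\wh E=\wh G\rtimes\wh\Z$, and $h$ extends to $\wh E\to\wh\Z$. A subgroup $L\leq E$ has the form $(L\cap G)\langle u\rangle$. Since $\wh\Z/\Z$ is torsion-free, it follows that
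\begin{equation}\label{e:height}
\{x\in\ol L\mid h(x)\in\Z\}=L\,\ol{L\cap G}.
\end{equation}
In particular, if $L\cap G$ is fully separable in $G$ then $L$ is fully separable in $E$.

\subsection{Profinite trees}

Call a cocompact action of a residually finite group $\Gamma$ on a tree $T$ \emph{efficient} if the vertex and edge stabilizers are finitely generated and fully separable. Suppose there are no inversions. Replacing each orbit $\Gamma/\Gamma_m$ of vertices or edges by $\wh\Gamma/\ol{\Gamma_m}$ gives a profinite tree $\wh T\supseteq T$, with $\wh\Gamma\backslash\wh T=\Gamma\backslash T$. We need the following facts; see \cite{Ri}, and \cite{RSZ,WZ} for the last two.

\begin{prop}\label{p:trees}
\begin{enumerate}
\item There are no finite circuits in $\wh T$. Any two vertices lie in a smallest connected profinite subgraph.
\item The fixed set of an element of $\wh\Gamma$ is empty or a connected profinite subgraph.
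\item If $u\in\Gamma$ is hyperbolic with axis $\ell$, then $\ol{\langle u\rangle}\cong\wh\Z$ acts freely on $\wh T$. For $p\in\ell$ we have $u^\lambda p\in T$ only if $\lambda\in\Z$.
\item The closure $\ol\ell=\ol{\langle u\rangle}\ell$ is the unique minimal $u$-invariant profinite subtree. Its proper connected profinite subgraphs are finite.
\end{enumerate}
\end{prop}

A profinite graph is \emph{connected} if every continuous map from its vertices to $\{0,1\}$ that agrees on the two ends of each edge is constant. This is much weaker than being connected by finite paths. All our profinite graphs have compact edge set. In such a graph, if it is connected and has more than one vertex, every vertex is an end of an edge: otherwise a clopen set would separate that vertex from all ends of edges. In particular, a connected profinite graph with finitely many edges is finite.

\section{Characteristic splittings of 3-manifolds}\label{s:jsj}

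\subsection{Cutting along annuli and tori}

Throughout this section $M$ is a compact, orientable, irreducible 3-manifold with incompressible (possibly empty) boundary, and $G=\pi_1(M)$ is not virtually polycyclic. The next theorem combines the theory of the characteristic submanifold \cite{JS,Jo} with geometrization. Its last assertion is Johannson's deformation theorem \cite[Theorem 24.2]{Jo}, or Mostow rigidity for closed hyperbolic $M$. See \cite{CM,AFW} for expositions.

\begin{thm}\label{t:jsj}
The frontier of the characteristic submanifold consists of incompressible tori and essential annuli. It cuts $M$ into pieces $W$ of three types.
\begin{itemize}
\item[\rm(S)] $W$ is Seifert-fibred, and its frontier is a union of fibres.
\item[\rm(I)] $W$ is an interval bundle over a compact surface of negative Euler characteristic, and its frontier is the part over the boundary of the surface.
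\item[\rm(H)] The double $DW$ of $W$ along $W\cap\partial M$ has hyperbolic interior of finite volume. If $W\cap\partial M$ is empty, we take $DW=W$.
\end{itemize}
Every automorphism of $G$ is induced by a homotopy equivalence that permutes the pieces, is a homotopy equivalence on each, and is a homeomorphism on the frontier and on the pieces of type {\rm(H)}.
\end{thm}

Let $T_0$ be the Bass--Serre tree of this splitting. Its vertices of valence one are collars of boundary tori, adjacent to pieces of type (H); we delete them with their edges. Its vertices of valence two are interval bundles over an annulus, M\"obius band, torus or Klein bottle; we regard them as interior points of edges. Call the resulting tree $T$. It may be a point, and $G$ may invert its edges. The stabilizer $G_e$ of an edge always means the pointwise stabilizer, which is $\Z$ or $\Z^2$.

For a vertex $v$ of $T$ of type (S), let $Z_v\leq G_v$ be generated by a regular fibre. For the other types put $Z_v=1$. By Theorem \ref{t:jsj}, the action of $G$ on $T$ extends to any mapping torus $E$ of $G$.

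\begin{lem}\label{l:jsj}
\begin{enumerate}
\item The group $Z_v$ is normal in $E_v$ and fixes every edge at $v$. If $v,w$ are adjacent then $Z_v\cap Z_w=1$.
\item If $v$ has type {\rm(H)}, with piece $W$, then $E_v$ is a retract of a mapping torus of $\pi_1(DW)$. It has a finite-index subgroup $G_v\times\langle\tau\rangle$, where $\tau$ fixes every edge at $v$.
\item The edge stabilizers $E_e$ are virtually abelian.
\end{enumerate}
\end{lem}
\begin{pf}
(1) Let $v$ have type (S). If $T$ is a point then $Z_v$ is the largest cyclic normal subgroup of $G$. Otherwise $v$ has valence at least three, so the frontier contains an annulus or the base orbifold is hyperbolic. In both cases $Z_v$ is the intersection of the incident groups $G_e$. If $Z_v\cap Z_w\neq1$, then the two fibrations match and extend over the intervening pieces of valence two. The maximality of the characteristic submanifold rules this out.

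(2) The first-return homeomorphism of $W$ doubles to a homeomorphism of $DW$ that commutes with the folding map $DW\to W$. This gives the retraction. By Mostow rigidity, some element of non-zero height centralizes $\pi_1(DW)$; let $\tau$ be its image in $E_v$. The cusp subgroups of $\pi_1(DW)$ form a malnormal family, so distinct edges at $v$ have distinct stabilizers in $G_v$. Hence $\tau$ fixes them all.

(3) This is clear if $G_e\cong\Z$, and follows from (2) if an end of $e$ has type (H). Otherwise both ends have type (S), and $E_e$ normalizes two independent cyclic subgroups of $G_e\cong\Z^2$.
\end{pf}

\subsection{Efficiency}

\begin{lem}\label{l:eff}
The action of $G$ on $T$ is efficient.
\end{lem}
\begin{pf}
Let $DM$ be the double of $M$, or $M$ itself if $M$ is closed. Doubling the splitting cuts $DM$ along incompressible tori into Seifert-fibred and hyperbolic pieces. Such a splitting is efficient by \cite[Theorem A]{WZ}. That theorem is stated for the JSJ decomposition, but its proof does not use minimality. Each vertex or edge group of $T_0$ is a retract of one for $DM$. It is therefore fully separable in $\pi_1(DM)$, and so in $G$.
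\end{pf}

\section{Finite extensions}

By the Scott core theorem, the prime decomposition, the loop theorem and residual finiteness (see \cite{AFW}), a virtual 3-manifold group has a characteristic subgroup $G$ of finite index that is torsion-free and is the fundamental group of a compact orientable 3-manifold. Any such $G$ is a free product of a free group and finitely many one-ended groups. Each one-ended factor is virtually polycyclic or is as in Section \ref{s:jsj}. Centralizers of elements of $G$ are finitely generated: see \cite[Section 2.5]{AFW} for closed irreducible manifolds, from which the general case follows by taking retracts and free products.

\begin{lem}\label{l:torsion}
A virtual 3-manifold group $N$ has finitely many conjugacy classes of elements of finite order.
\end{lem}
\begin{pf}
The conclusion is standard for virtually polycyclic groups, and for groups hyperbolic relative to virtually abelian subgroups \cite[Theorem 4.2]{Os1}. It passes from $\Gamma/Z$ to $\Gamma$ when $Z$ is infinite cyclic and normal, because the torsion elements in a coset of $Z$ lie in at most two classes.

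By accessibility \cite{Du} we may assume that $N$ is one-ended, and hence that it has a normal subgroup $G$ of finite index as in Section \ref{s:jsj}. Let $\sigma\in N$ have order $m$, and form $E=G\rtimes\langle t\rangle$ with $t$ acting as $\sigma$. The torsion elements of $G\sigma$ correspond $G$-equivariantly to the elements $b\in Gt$ with $b^m=t^m$. The central element $t^m$ is elliptic on $T$, for otherwise $G$ would preserve a line and be virtually polycyclic. So each such $b$ fixes a vertex $v$ of the barycentric subdivision, and gives a torsion element of $E_v/\langle t^m\rangle$.

This last group is a finite extension of $G_v$. It is virtually abelian, or cyclic-by-hyperbolic, or hyperbolic relative to virtually abelian subgroups. As there are finitely many $G$-orbits of vertices, the first paragraph completes the proof.
\end{pf}

\begin{prop}\label{p:finite}
Let $N$ be a virtual 3-manifold group, and let $G$ be a characteristic subgroup as at the start of this section. If $G\in\cS$ then $N\in\cS$.
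\end{prop}
\begin{pf}
Let $E=N\rtimes\langle t\rangle$. The finite-index subgroup $G\rtimes\langle t\rangle$ is well separated, so $E$ has (D). Let $U\leq E$ have finite index, let $a\in U$, and put $K=U\cap G$. We must show that $a^U$ is separable.

Form $G\rtimes\langle s\rangle$ with $s$ acting as $a$. The set $s^K$ is separable there. So $s^Ks^{-1}=a^Ka^{-1}$ is separable in $G$, and $a^K$ is separable in $E$. If $C_E(a)\not\leq N$, then $KC_U(a)$ has finite index in $U$. In this case $a^U$ is a finite union of conjugates of $a^K$, and we are done.

Suppose that $C_E(a)\leq N$, and choose $m\geq1$ with $c=a^m\in G$. We claim that $C_E(c)\leq N$. Put $H=C_G(c)$. The $m$th roots of $c$ in $Ga$ lie in $Ha$, and correspond to torsion elements of $H\rtimes\Z/m$, where the generator acts as $a$. By Lemma \ref{l:torsion} they fall into finitely many $H$-classes. So if $u\in C_E(c)$, then two of the roots $u^iau^{-i}$ are conjugate in $G$. Hence $C_E(a)$ contains an element whose height is a non-zero multiple of $h(u)$, and $h(u)=0$ as claimed.

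Now let $b=\gamma a\gamma^{-1}\in U$ with $\gamma\in\ol U$. Lemma \ref{l:approx}, applied to $c$, gives $\gamma\in E\,\ol{C_E(c)}$. Thus $h(\gamma)\in\Z$, and $\gamma\in U\ol K$ by (\ref{e:height}). Since $a^K$ is separable, $b\in a^U$.
\end{pf}

\section{Mapping tori acting on trees}

\subsection{Double cosets and hyperbolic elements}

Hyperbolic elements can be handled much as in \cite{RSZ,WZ}.

\begin{prop}\label{p:hyp}
Let $\Gamma$ act efficiently and without inversions on a tree $T$. Suppose that the edge stabilizers are virtually abelian and the vertex stabilizers have {\rm(D)}. Then $\Gamma$ has {\rm(D)}, and the conjugacy class of every hyperbolic element is separable.
\end{prop}
\begin{pf}
Let $H$ be a finitely generated virtually abelian subgroup fixing a vertex $v$, and let $m$ be a vertex or edge of $T$. We first show that
\begin{equation}\label{e:path}
\eta\in\ol H\ \text{ and }\ \eta m\in T\quad\Longrightarrow\quad\eta\in H\,\ol{H_m}.
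\end{equation}
As $\wh T$ has no circuits, $\eta$ carries the path $[v,m]$ into $T$. If $e$ is its first edge then $\eta\in\Gamma_v\ol{\Gamma_e}$, and Lemma \ref{l:approx} in $\Gamma_v$ gives $\eta\in H\,\ol{H_e}$. Now replace $H$ by $H_e$ and continue along the path.

\medskip
{\it Double cosets.} Let $H,K$ be finitely generated abelian subgroups, and let $g=\eta\kappa\in\Gamma$ with $\eta\in\ol H$ and $\kappa\in\ol K$. Suppose first that both subgroups are elliptic, and that $K$ fixes the vertex $w$. Then $\eta w=gw\in T$, so by (\ref{e:path}) we may assume $\eta\in\ol{H_w}$. Then $g\in\Gamma_w$, and $g\in H_wK$ by property (D) for $\Gamma_w$.

In general, either $H$ fixes a vertex, which we call $\ell_H$, or $H=H_0\times\langle u\rangle$, where $u$ is hyperbolic with axis $\ell_H$ and $H_0$ fixes $\ell_H$ pointwise. Define $\ell_K$ in the same way. If $\ell_H=\ell_K$ is a line, let $L\leq\Gamma$ consist of the elements that act on it by translations. Then $L$ is virtually polycyclic. It is fully separable, by Proposition \ref{p:trees}(3) and the separability of all subgroups of edge stabilizers. So $g\in HK$ by Theorem \ref{t:known}.

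Suppose that $\ell_H$ is a line different from $\ell_K$, and write $\eta=\eta_0u^\lambda$ with $\eta_0\in\ol{H_0}$. Take vertices $p\in\ell_H$ and $q\in\ell_K$. The finite path $\eta^{-1}[p,gq]$ joins $u^{-\lambda}p$ to $\kappa q\in\ol{\ell_K}$. So $p$ and $u^{-\lambda}p$ lie in a connected profinite graph made of $\ol{\ell_K}$ and two finite paths. If $\lambda\notin\Z$, this graph contains $\ol{\ell_H}$, by Proposition \ref{p:trees}(4). Since $\ol{\ell_H}$ has no isolated points, we would get $\ell_H\subseteq\ol{\ell_K}\cap T=\ell_K$, which is false. Thus $\lambda\in\Z$. The same holds for $K$, and we are reduced to the elliptic case.

\medskip
{\it Conjugacy.} Let $a$ be hyperbolic and $b=\gamma a\gamma^{-1}\in\Gamma$. By Proposition \ref{p:trees}, $b$ is hyperbolic, and $\gamma$ maps the closure of the axis of $a$ to that of $b$. Let $e$ be an edge of the axis of $a$. After multiplying $\gamma$ by an element of $\ol{\langle b\rangle}$, we have $\gamma e\in T$, and so $\gamma ae=b\gamma e\in T$. Replacing $b$ by a conjugate, we may assume that $\gamma\in\ol{\Gamma_e}$, and then by (\ref{e:path}) that $\gamma\in\ol J$, where $J=\Gamma_e\cap\Gamma_{ae}$.

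Now $a^{-1}b=(a^{-1}\gamma a)\gamma^{-1}$ lies in $\ol{\Gamma_e}\cap\Gamma=\Gamma_e$. In the virtually abelian group $\Gamma_e\times\Gamma_e$, the product of the subgroup $\{(a^{-1}xa,x)\mid x\in J\}$ with the diagonal is separable, and its closure contains $(a^{-1}b,1)$. Hence $b=xax^{-1}$ for some $x\in J$.
\end{pf}

\subsection{Sparse actions}

Call a subset of a profinite completion $\wh V$ \emph{small} if it lies in the union of the $\wh V$-conjugacy classes of finitely many elements of $V$. Let $Q$ be a mapping torus, and let $\Lambda$ be a $Q$-set with finitely many orbits and fully separable stabilizers. Replacing each orbit $Q/Q_e$ by $\wh Q/\ol{Q_e}$ gives a $\wh Q$-space $\wh\Lambda\supseteq\Lambda$.

\begin{defn}\label{d:sparse}
The $Q$-set $\Lambda$ is \emph{sparse} if, for all $e\in\Lambda$, $n\in\Z$ and $a\in Q$, the following subsets of $\ol{Q_e}$ are small:
\begin{itemize}
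\item[\rm(i)] the elements of height $n$ that fix a second point of $\wh\Lambda$;
\item[\rm(ii)] the elements that are conjugate to $a$ in $\wh Q$.
\end{itemize}
\end{defn}

\begin{rem}\label{r:sparse}
Two cases are immediate. If $h$ is injective on $Q_e$, then both conditions hold at $e$, by (\ref{e:height}). If $a$ fixes exactly one point $f$ of $\wh\Lambda$, and $f\in\Lambda$, then {\rm(ii)} holds for $a$. Indeed, if $\gamma a\gamma^{-1}$ fixes $e$ then $\gamma f=e$, so $\gamma\in\ol{Q_e}\,g$ for any chosen $g\in Q$ with $gf=e$.
\end{rem}

\begin{lem}\label{l:sparsefi}
Suppose the stabilizers of $\Lambda$ are finitely generated and virtually abelian, and let $Q'\leq Q$ have finite index. Then $\Lambda$ is sparse for $Q$ if and only if it is sparse for $Q'$.
\end{lem}
\begin{pf}
A small subset of $\ol{Q_e}$ meets $\ol{Q'_e}$ in a small subset of the latter. This gives one implication. For the other, choose $m\geq1$ so that all $m$th powers in $\wh Q$ lie in $\ol{Q'}$. The $\wh Q$-class of $a^m$ is a finite union of $\ol{Q'}$-classes of elements of $Q'$. Hence the $m$th powers of the elements in (i) or (ii) form a small set. It remains to show that $\{x\in\wh V\mid x^m=c\}$ is small, for $V=Q_e$ and $c\in V$.

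Let $A\lhd V$ be free abelian of finite index, and fix $s\in V$. For $y\in\wh A$ we have $(ys)^m=\nu(y)s^m$, where $\nu=1+s+\cdots+s^{m-1}\in\mathrm{End}(A)$. An integral linear system that is solvable over $\wh\Z$ is solvable over $\Z$. So if $\wh As$ contains a root of $c$, we may assume $s^m=c$. The roots in $\wh As$ are then the elements $ys$ with $y\in\ol{\ker\nu}$. The map $1-s$ is injective on $\ker\nu$, so its image has finite index there. Conjugating by $\ol{\ker\nu}$ therefore moves $y$ into a fixed finite subset of $\ker\nu$.
\end{pf}

\subsection{A combination theorem for mapping tori}

The \emph{link} of a vertex is the set of edges incident to it.

\begin{thm}\label{t:comb}
Let $E$ be a mapping torus of $G$, acting on a tree $T$, possibly with inversions. Suppose that $G$ acts efficiently and that:
\begin{enumerate}
\item each $E_v$ is well separated;
\item each $E_e$ is virtually abelian, and each $G_e$ is free abelian of rank at most two;
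\item there are cyclic, possibly trivial, subgroups $Z_v\leq G_v$ such that $Z_v$ is normal in $E_v$ and fixes the link of $v$, and $Z_v\cap Z_w=1$ for adjacent $v,w$;
\item the link of each vertex $v$ is sparse for $E_v/Z_v$.
\end{enumerate}
Then $E$ is well separated.
\end{thm}
\begin{pf}
By (\ref{e:height}), $E$ acts efficiently. Proposition \ref{p:hyp}, applied to the barycentric subdivision, gives (D) and deals with hyperbolic elements. The hypotheses pass to subgroups of finite index, by Lemma \ref{l:sparsefi}. So it suffices to show that elliptic elements $a$ and $b=\gamma^{-1}a\gamma$ of $E$, with $\gamma\in\wh E$, are conjugate in $E$. We shall use the following consequence of efficiency and the conjugacy separability of stabilizers.

\medskip\noindent
$(*)$ {\it If $x,x'\in E$ fix vertices $u,u'$ of $T$ or its subdivision, and some $\delta\in\wh E$ satisfies $\delta u=u'$ and $\delta x\delta^{-1}=x'$, then $x$ and $x'$ are conjugate in $E$.}
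\medskip

If $a$ inverts an edge, it fixes just one vertex of the subdivided profinite tree, and $(*)$ applies. Otherwise $a$ lies in the subgroup of index at most two that preserves the bipartition of $T$, and $a^E$ is a union of at most two classes of that subgroup. We may therefore assume that $E$ has no inversions.

Let $a$ fix the vertex $v_a\in T$ and let $b$ fix $v_b\in T$. The fixed set $Y\subseteq\wh T$ of $a$ is a connected profinite graph containing $v_a$ and $\gamma v_b$. By $(*)$ we may assume these vertices are distinct, so every vertex of $Y$ is an end of an edge of $Y$.

\medskip
{\it Step 1: singular edges.} Take one edge $e$ of $T$ from each orbit, and let $v$ be an end of $e$. By hypothesis 4 there is a finite set $R(e,v)\subseteq E_e$ such that the closed set
\[
\Sigma(e,v)=\big(R(e,v)\,\ol{Z_v}\big)^{\ol{E_e}}
\]
contains every $x\in\ol{E_e}$ with one of the following properties:
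\begin{itemize}
\item $h(x)=h(a)$, and $x$ fixes a second edge of $\wh T$ at $v$;
\item $x$ is conjugate in $\ol{E_v}$ to $gag^{-1}$, where $g\in E$ and $gv_a=v$;
\item $x$ is conjugate in $\ol{E_v}$ to $gbg^{-1}$, where $g\in E$ and $gv_b=v$.
\end{itemize}
Call an edge $\delta e$ of $Y$ \emph{singular at} $\delta v$ if $\delta^{-1}a\delta\in\Sigma(e,v)$. This condition is well defined, closed, and invariant under $C=C_{\wh E}(a)$. If $u$ is $v_a$, or $\gamma v_b$, or a vertex lying on two edges of $Y$, then every edge of $Y$ at $u$ is singular at $u$.

Let $Y'$ be the closed subgraph consisting of the vertices at which some edge is singular, and the edges that are singular at both ends.

\medskip
{\it Step 2: $Y'$ is connected.} Let $\chi$ be a continuous $\{0,1\}$-valued function on the vertices of $Y'$ that agrees on the ends of each edge of $Y'$. If an edge $y$ of $Y$ is singular at $u$, put $\chi(y)=\chi(u)$. This defines a continuous function on a closed set of edges. Extend it continuously to all edges of $Y$. Two distinct edges at a vertex are both singular there, so they have the same value. We can therefore give each vertex of $Y$ the value of its edges. The resulting function extends $\chi$, and is continuous by compactness. It agrees on the ends of each edge of $Y$, so it is constant.

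\medskip
{\it Step 3: if $e$ has ends $v,w$, then $\Sigma(e,v)\cap\Sigma(e,w)$ is small.} This is clear if $Z_v$ or $Z_w$ is trivial. Otherwise $Z_v\times Z_w$ has finite index in $G_e\cong\Z^2$. Its centralizer $A$ in $E_e$ is normal of index at most four. It is abelian, since it centralizes $G_e$ and $A/G_e$ is cyclic. Let $x$ lie in the intersection.

If $x\notin\ol A$, then $x$ inverts one of the two cyclic groups, say $Z_v=\langle z\rangle$. So $x$ is conjugate to some $rz^\lambda$, where $r\in R(e,v)$ inverts $z$. Conjugating by $\ol{Z_v}$ turns this into $r$ or $rz$.

If $x\in\ol A$, then $x=r\zeta=r'\zeta'$ with $\zeta\in\ol{Z_v}$ and $\zeta'\in\ol{Z_w}$. Here $r,r'$ are among the finitely many conjugates of the elements of $A\cap R(e,v)$ and $A\cap R(e,w)$. Now
\[
\zeta\zeta'^{-1}=r^{-1}r'\in(\ol{Z_v}\times\ol{Z_w})\cap E_e=Z_v\times Z_w.
\]
So $\zeta$ lies in $Z_v$ and is determined by $r$ and $r'$. This leaves finitely many possibilities for $x$, all in $E_e$.

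\medskip
{\it Step 4: a finite path.} By Step 3, every edge of $Y'$ can be written as $\delta e$ with $\delta^{-1}a\delta$ in a fixed finite subset of $E_e$. Edges with the same $e$ and the same $\delta^{-1}a\delta$ lie in one $C$-orbit. Thus $C\backslash Y'$ is a connected profinite graph with finitely many edges, and so is a finite connected graph. Lift a path from it. After multiplying $\gamma$ on the left by an element of $C$, we obtain a finite path in $Y'$, with vertices $v_a=u_0,\ldots,u_m=\gamma v_b$ and edges $y_1,\ldots,y_m$.

Choose $\delta_i$ with $\delta_i^{-1}y_i\in T$ and $\delta_i^{-1}a\delta_i\in E$, and put $\delta_0=1$ and $\delta_{m+1}=\gamma$. For $0\leq i\leq m$, both $\delta_i^{-1}u_i$ and $\delta_{i+1}^{-1}u_i$ lie in $T$. By $(*)$, consecutive elements $\delta_i^{-1}a\delta_i$ are conjugate in $E$. The first is $a$ and the last is $b$.
\end{pf}

\begin{rem}\label{r:freesplit}
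Suppose $G$ acts cocompactly with trivial edge stabilizers. The action is efficient, since free factors are retracts. Hypotheses 2--4 hold with $Z_v=1$, by Remark \ref{r:sparse}. So only hypothesis 1 needs checking.
\end{rem}

\section{Free products}

\subsection{Automorphisms of free products}

Let $G=A_1*\cdots*A_k*F$ be finitely generated, with the $A_i$ non-trivial and $F$ free of rank $r$. The $A_i$, taken up to conjugacy, form a \emph{free factor system}. It is \emph{proper} if it is not $\{G\}$. The number $k+r$ is the \emph{Kurosh rank}. We need the following theorem of Dahmani and Li \cite[Lemma 1.4, Propositions 1.12 and 1.13, Corollary 2.3]{DL}. The description of the $B_j$ is \cite[Proposition 3.4]{AGH}.

\begin{thm}\label{t:DL}
Suppose that $k+r\geq2$ and that $\phi\in\mathrm{Aut}(G)$ permutes the conjugacy classes of the $A_i$. After replacing $\phi$ by a positive power, there is a proper free factor system $\cF$, with each $A_i$ conjugate into a member of $\cF$, such that $E=G\rtimes_\phi\Z$ satisfies one of the following.
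\begin{itemize}
\item[\rm(a)] $E$ acts on a tree on which $G$ has one orbit of edges and trivial edge stabilizers. The vertex stabilizers in $G$ are the conjugates of the members of $\cF$.
\item[\rm(b)] $G$ is hyperbolic relative to a finite family $\{B_j\}$, consisting of the members of $\cF$ and some infinite cyclic groups. The group $E$ is hyperbolic relative to the normalizers $P_j=N_E(B_j)$, and $P_j\cap G=B_j$ and $GP_j=E$.
\end{itemize}
\end{thm}

\subsection{Dehn filling}

The next proposition handles case (b). The reduction to hyperbolic mapping tori follows \cite{DHKT}.

\begin{prop}\label{p:relhyp}
Let $E$, $G$, $P_j$ and $B_j$ be as in case {\rm(b)}. Suppose that $G$ is torsion-free and residually finite, and that the $B_j$ are fully separable. Put $\Lambda=\coprod_jE/P_j$.
\begin{enumerate}
\item An element of $\wh E$ of infinite order and integer height fixes at most one point of $\wh\Lambda$. If the element lies in $E$, any point that it fixes lies in $\Lambda$.
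\item If $G$ has {\rm(D)} and the $P_j$ are well separated, then $E$ is well separated.
\end{enumerate}
\end{prop}
\begin{pf}
Let $K_{j,n}$ be the intersection of the subgroups of index at most $n$ in $B_j$, and let $\pi_n:E\to E_n$ kill all the $K_{j,n}$. Every finite quotient of $E$ factors through $E_n$ for large $n$. Since $GP_j=E$, we have $E_n=G_n\rtimes\Z$, where $G_n$ is the corresponding filling of $G$. For large $n$ the following hold.
\begin{itemize}
\item The groups $E_n$ and $G_n$ are hyperbolic relative to $\{P_j/K_{j,n}\}$ and $\{B_j/K_{j,n}\}$, and $\pi_n$ is injective on any prescribed finite set \cite[Theorem 1.1]{Os2}.
\item The cusped spaces $X_n$ of the $E_n$ are uniformly hyperbolic. The ball of any prescribed radius about $1$ in the locally finite cusped space $X$ of $E$ maps isomorphically onto a ball in $X_n$ \cite[Theorem 2.19]{GM}.
\item The stabilizers of distinct points of $\coprod_jE_n/\pi_n(P_j)$ meet in groups of uniformly bounded order \cite[Proposition 3.4]{GM}.
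\end{itemize}
In particular $G_n$ and $E_n$ are hyperbolic. Dahmani, Krishna and Mutanguha \cite{DKM} proved that hyperbolic hyperbolic-by-cyclic groups are cocompactly cubulated. So $E_n$ is virtually compact special \cite{Ag}, and has (C) by the theorem of Minasyan and Zalesskii \cite{MZ}.

If $a\in E$ is loxodromic, there is an $a$-invariant quasi-geodesic through $1$ in $X$. Its image in $X_n$ is a local quasi-geodesic on a scale tending to infinity. So for large $n$ it is a quasi-geodesic with constants independent of $n$, and $\pi_n(a)$ is loxodromic.

\medskip\noindent
(1) Let $x\in\ol{P_j}$ have infinite order and integer height, and suppose $y=\gamma x\gamma^{-1}\in\ol{P_k}$. As the kernel of the height on $\pi_n(P_j)$ is finite, (\ref{e:height}) gives $\pi_n(x)\in\pi_n(P_j)$. Likewise $\pi_n(y)\in\pi_n(P_k)$. For large $n$ their order exceeds the uniform bound above. By Lemma \ref{l:approx}, $\pi_n(\gamma)$ is a limit of elements of $E_n$ conjugating $\pi_n(x)$ to $\pi_n(y)$. Hence $j=k$, and all these elements lie in $\pi_n(P_j)$. Letting $n$ grow gives $\gamma\in\ol{P_j}$.

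If $a\in E$ is conjugate to $x$, then $\pi_n(a)$ is conjugate to $\pi_n(x)$ in $E_n$. So $a$ is not loxodromic, and it fixes a point of $\Lambda$.

\medskip\noindent
(2) Let $U\leq E$ have finite index. Let $a$ and $b=\gamma a\gamma^{-1}$ be non-trivial elements of $U$, with $\gamma\in\ol U$. Suppose $a$ fixes a point $p\in\Lambda$, with stabilizer $P$. By (1), $\gamma p\in\Lambda$, so $\gamma\in U\,\ol{P\cap U}$. As $P\cap U$ is fully separable and conjugacy separable, $b\in a^U$.

We may now assume that $a$ and $b$ are loxodromic. For large $n$ we have $\ker\pi_n\leq U$, and some $u_n\in\pi_n(U)$ conjugates $\pi_n(a)$ to $\pi_n(b)$. It carries the quasi-geodesic of $\pi_n(a)$ uniformly close to that of $\pi_n(b)$. After multiplication by a power of $\pi_n(b)$, it moves $1$ a uniformly bounded distance. So one element $u\in U$ has $\pi_n(u)=u_n$ for infinitely many $n$, and then $uau^{-1}=b$. This proves (C).

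For (D), let $H,K$ be finitely generated abelian subgroups and let $g=\eta\kappa\in E$, with $\eta\in\ol H$ and $\kappa\in\ol K$. Put $L=\langle H,K\rangle$. If $L$ is parabolic, use (D) in $P_j$. If $L$ is cyclic then $HK=L$ is separable, by (\ref{e:height}) and (D) for $G$. Otherwise $L$ contains a non-abelian free group whose non-trivial elements are loxodromic. A non-trivial commutator $w$ in this free group lies in $G$. Its centralizer in $E$ is cyclic, so also lies in $G$.

Now $\eta$ centralizes $H$, and $\eta=g\kappa^{-1}$ conjugates $K$ to $gKg^{-1}$. So $\eta w\eta^{-1}\in E$, and Lemma \ref{l:approx} gives $\eta\in E\,\ol{C_E(w)}$. Hence $\eta$ and $\kappa$ have integer height. By (\ref{e:height}) we may replace $H,K$ by $H\cap G,K\cap G$, and apply (D) in $G$.
\end{pf}

\subsection{Proof of Theorem \ref{t:free}}

Let $G$ be as in Theorem \ref{t:free}, and let $S$ be a Bass--Serre tree for the given decomposition. Every automorphism permutes the non-trivial vertex stabilizers. Theorem \ref{t:DL} only applies to a power of an automorphism, and the next two lemmas will let us take roots.

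Call $\phi$ \emph{bounded} if, for each $g\in G$, the translation lengths of the elements $\phi^i(g)$ on $S$ are bounded. This depends only on the outer class of $\phi$, and not on the choice of $S$. It passes to powers, to roots, and to restrictions to invariant free factors.

\begin{lem}\label{l:bounded}
If $\phi$ is bounded then $E=G\rtimes_\phi\Z$ is well separated.
\end{lem}
\begin{pf}
We use induction on the Kurosh rank. If it is at most one then $G$ is $1$, $\Z$ or $A_1$. Otherwise choose a maximal proper free factor system whose conjugacy classes are permuted by $\phi$. Then $\phi$ is irreducible relative to this system, so it is represented by a train track map $f:T\to T$ with irreducible transition matrix \cite{FM,Ly}. Here $T$ is a cocompact $G$-tree with trivial edge stabilizers, and its non-trivial vertex stabilizers form the chosen system.

If the Perron--Frobenius eigenvalue exceeded one, an element with legal axis would grow exponentially on $T$, and hence on $S$. So the matrix is a permutation matrix, and $f$ is an automorphism of $T$. Thus $E$ acts on $T$. The result follows from the inductive hypothesis and Remark \ref{r:freesplit}.
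\end{pf}

\begin{lem}\label{l:hull}
Let $E$ be a mapping torus of $G$, and let $c\in E$ have non-zero height. Then $C_E(c)$ lies in a well separated subgroup $L$ such that $\wh L\to\wh E$ is injective.
\end{lem}
\begin{pf}
Call a subgroup of $G$ \emph{full} if it contains every vertex stabilizer of $S$ that it meets non-trivially. Let $B$ be the smallest full subgroup containing $H=C_G(c)$. It is normalized by $C_E(c)$. Put $L=B\,C_E(c)$, so that $L\cap G=B$.

Collins and Turner \cite{CT} proved that the fixed subgroup of an automorphism of $G$ has finite Kurosh rank. So $H$ acts cocompactly on a subtree $Y\subseteq S$. Suppose $H'\leq B$ is generated by $H$ and the stabilizers in $G$ of some vertices of $Y$. Then $H'Y$ is a subtree, so it contains every vertex with non-trivial stabilizer in $H'$. If $H'$ is not full, we can therefore adjoin the stabilizer of a vertex of $Y$ in a new $H$-orbit, staying inside $B$. This process stops. Hence $B$ acts cocompactly on the subtree $BY$, and is a free product of a finitely generated free group and finitely many conjugates of the $A_i$.

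Fix a vertex $o\in S$. The elements $g\in G$ for which $d(o,c^igc^{-i}o)$ is bounded form a subgroup containing $H$. This subgroup is full, because a non-trivial elliptic element moves $o$ by twice the distance to its fixed vertex. So it contains $B$, and $c$ acts on $B$ as a bounded automorphism. By Lemma \ref{l:bounded}, $L$ is well separated.

It remains to see that $\wh B\to\wh G$ is injective. Replace each $A_i$ by a finite quotient, both in $G$ and in the vertex groups of $B$. This gives a homomorphism $B'\to G'$ of virtually free groups. The vertices of $BY$ with trivial stabilizer in $B$ have finite valence and lie in finitely many orbits. So, if the finite quotients are large enough, the map of graphs of groups is still an immersion, and $B'$ embeds in $G'$. Finitely generated subgroups of virtually free groups are fully separable, and every finite quotient of $B$ factors through such a $B'$.
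\end{pf}

\begin{pfof}{Theorem \ref{t:free}}
Again we use induction on the Kurosh rank, which we may assume is at least two. The group $G$ has (D), by Proposition \ref{p:hyp} applied to $S$. Let $E$ be a mapping torus of $G$. A finite-index subgroup $E'\geq G$ satisfies (a) or (b) of Theorem \ref{t:DL}, and the members of $\cF$ lie in $\cS$ by induction. Free factors and cyclic subgroups of $G$ are fully separable. So $E'$ is well separated, by Remark \ref{r:freesplit} or Proposition \ref{p:relhyp}. In particular $E$ has (D).

Let $U\leq E$ have finite index, and let $a$ and $b=\gamma a\gamma^{-1}$ lie in $U$, with $\gamma\in\ol U$. If $a\in E'$, then $b\in a^U$ by Lemma \ref{l:approx} applied to $U$. Otherwise some power $c$ of $a$ lies in $E'$ and has non-zero height. By the same lemma, after conjugating $b$ in $U$ we may assume that $\gamma\in\ol{C_U(c)}$. Then $a,b\in C_U(c)$. With $L$ as in Lemma \ref{l:hull}, they are conjugate in the profinite completion of $L\cap U$, and hence in $L\cap U$.
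\end{pfof}

\subsection{Sparse actions of free-by-cyclic groups}

The same induction supplies the sparse links that we shall need.

\begin{prop}\label{p:sparsefree}
Let $F=C_1*\cdots*C_k*F'$ be a finitely generated free group, with the $C_i$ infinite cyclic. Let $Q$ be a mapping torus of $F$ that preserves the set $\Lambda$ of $F$-conjugates of the $C_i$. Then $\Lambda$ is sparse.
\end{prop}
\begin{pf}
If $F$ has rank at most one then $\Lambda$ has at most one point, and the result is clear. Otherwise, by Lemma \ref{l:sparsefi}, we may assume that $Q$ satisfies (a) or (b) of Theorem \ref{t:DL} for the system $\{C_i\}$. Let $\Lambda'$ be the set of conjugates of members of $\cF$.

We claim that $\Lambda'$ is sparse. In case (b) this follows from Proposition \ref{p:relhyp}(1) and Remark \ref{r:sparse}, since $\wh Q$ is torsion-free. In case (a), $\Lambda'$ is the vertex set of the tree. An element of $\ol{Q_v}$ that fixes a second vertex fixes an edge at $v$. The closure of an edge stabilizer has at most one element of height $n$, and that element lies in $Q$. This proves (i). It also proves (ii) when $a$ fixes two points of $\wh{\Lambda'}$. If $a$ fixes exactly one, then $a$ is elliptic and Remark \ref{r:sparse} applies.

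Inclusion of subgroups gives an equivariant map $\Lambda\to\Lambda'$. Let $e\mapsto v$, and let $\Lambda_v$ be the fibre over $v$. By induction on the rank, $\Lambda_v$ is sparse for $Q_v$. Its completion is the fibre of $\wh\Lambda\to\wh{\Lambda'}$ over $v$. So the elements of $\ol{Q_e}$ of height $n$ that fix a second point of this fibre form a small set. By the claim, all the other elements in (i) and (ii) lie in a small subset of $\ol{Q_v}$. Such a subset meets $\ol{Q_e}$ in a small set, by condition (ii) for $\Lambda_v$.
\end{pf}

\section{3-manifold groups}

\subsection{The pieces}

Let $M$, $G$ and $T$ be as in Section \ref{s:jsj}, and let $E$ be a mapping torus of $G$. In view of Lemmas \ref{l:jsj} and \ref{l:eff}, only hypotheses 1 and 4 of Theorem \ref{t:comb} are left to verify.

\begin{lem}\label{l:H}
If $v$ has type {\rm(H)}, then $E_v$ is well separated and the link $\Lambda$ of $v$ is sparse.
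\end{lem}
\begin{pf}
Let $W$ be the piece and put $\pi=\pi_1(DW)$. In a mapping torus of $\pi$, the centralizer of $\pi$ is infinite cyclic and the quotient is a lattice in $\mathrm{Isom}(\mathbb H^3)$, by Mostow rigidity. The mapping torus is therefore well separated, by Theorem \ref{t:known} and Lemma \ref{l:ext}. So is its retract $E_v$.

Let $\Delta$ be the $\pi$-set of cusp subgroups. The retraction $\rho:\pi\to G_v$ sends the cusp subgroup containing $G_e$ onto $G_e$. Applying $\rho$ shows that the natural map $\wh\Lambda\to\wh\Delta$ is injective, and that the preimage of $\Delta$ is $\Lambda$.

The closures of the cusp subgroups form a malnormal family in $\wh\pi$ \cite[Lemma 4.5]{WZ2}. That is, a non-trivial element of $\wh\pi$ fixes at most one point of $\wh\Delta$. Suppose $1\neq g\in\pi$ fixes such a point. Lift $\pi$ to $SL_2$ over a finitely generated subring of $\mathbb C$. Then $(\mathrm{tr}\,g)^2=4$ in every finite quotient of this ring, so $g$ is parabolic and the point lies in $\Delta$.

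Thus a non-trivial element of $\wh{G_v}$ fixes at most one point of $\wh\Lambda$, and this point lies in $\Lambda$ if the element lies in $G_v$. By Remark \ref{r:sparse}, $\Lambda$ is sparse for the group $G_v\times\langle\tau\rangle$ of Lemma \ref{l:jsj}. Now apply Lemma \ref{l:sparsefi}.
\end{pf}

\begin{lem}\label{l:SI}
Suppose that $T$ is not a point and that $v$ has type {\rm(S)} or {\rm(I)}. Then $E_v$ is well separated, and the link $\Lambda$ of $v$ is sparse for $E_v/Z_v$.
\end{lem}
\begin{pf}
The group $G_v/Z_v$ is the fundamental group of a compact 2-orbifold $O$ with non-empty boundary, so it is virtually free. It lies in $\cS$, by Theorem \ref{t:free} and Proposition \ref{p:finite}. Subgroups of $Z_v$ are separable, since $Z_v$ lies in an edge group. So $E_v$ is well separated, by Lemma \ref{l:ext}.

Choose a surface that finitely covers $O$, with fundamental group $F$. If $O$ is hyperbolic, take one with at least three boundary components. By Lemma \ref{l:sparsefi}, we may replace $E_v/Z_v$ by a mapping torus $Q$ of $F$ that preserves each $F$-orbit in $\Lambda$. Each orbit is either free, or is the set of lifts to the universal cover of a boundary component of the surface.

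At points of free orbits, Remark \ref{r:sparse} applies. Moreover, the elements of height $n$ that fix a point in the completion of a given free orbit are all conjugate to one element of $Q$. Their contribution to (i) at other points is therefore covered by (ii). So it suffices to show that the union of any one or two non-free orbits is sparse.

The corresponding boundary components do not exhaust the boundary of the surface. This is clear if $O$ is hyperbolic. If the surface is an annulus, it holds because $v$ has valence greater than two. Hence the corresponding cyclic subgroups form a free factor system of $F$, and Proposition \ref{p:sparsefree} applies.
\end{pf}

\subsection{Proof of Theorem \ref{t:main}}

\begin{prop}\label{p:oneended}
If $M$ is as in Section \ref{s:jsj}, then $G=\pi_1(M)\in\cS$.
\end{prop}
\begin{pf}
If $T$ is not a point, we have verified all the hypotheses of Theorem \ref{t:comb}. If $T$ is a point of type (H), use Lemma \ref{l:H}. This covers every $M$ that is neither Seifert-fibred nor an interval bundle over a closed surface.

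Next let $G$ be the fundamental group of a closed orientable hyperbolic surface. A mapping torus $E$ of $G$ is the fundamental group of a closed 3-manifold. If the monodromy has finite order in $\mathrm{Out}(G)$, then $C_E(G)$ is infinite cyclic and $E/C_E(G)$ is a virtual surface group, so Lemma \ref{l:ext} applies. Otherwise no finite cover of this 3-manifold is Seifert-fibred. Then $E\in\cS$, by the first paragraph and Proposition \ref{p:finite}, and in particular $E$ is well separated. So $G\in\cS$. By Proposition \ref{p:finite}, every group that is virtually a closed hyperbolic surface group lies in $\cS$. This settles the case of interval bundles.

Finally, let $M$ be Seifert-fibred. The fibre subgroup $Z$ is characteristic, and its subgroups are separable \cite{Ni}. The quotient $G/Z$ is virtually free or virtually a closed hyperbolic surface group, so it lies in $\cS$. Lemma \ref{l:ext} completes the proof.
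\end{pf}

\begin{pfof}{Theorem \ref{t:main}}
Choose a torsion-free characteristic subgroup $G$ of finite index in $N$ that is the fundamental group of a compact orientable 3-manifold. The one-ended free factors of $G$ lie in $\cS$, by Theorem \ref{t:known} if they are virtually polycyclic and by Proposition \ref{p:oneended} otherwise. Theorem \ref{t:free} gives $G\in\cS$, and Proposition \ref{p:finite} gives $N\in\cS$.
\end{pfof}

\end{document}
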